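\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Mass}{\mathbf M}
\newcommand{\Flat}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathbf m}
\newcommand{\dbar}{\bar\partial}
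\newcommand{\eps}{\varepsilon}
\newcommand{\wC}{\widehat C}
\newcommand{\wE}{\widehat E}
\newcommand{\Hopf}{\operatorname{Hopf}}
\newcommand{\Sing}{\operatorname{Sing}^*}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Almost Minimizing Surfaces of Infinite Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a closed manifold of sufficiently large dimension, and let $K$ be a nonempty closed nowhere dense subset of a circle.
We construct a smooth metric on $M$ and closed embedded strictly stable minimal surfaces whose varifold limit is smooth outside a copy of $K$ and has infinite genus near every point of $K$.
The limit is almost minimizing in all of $M$.
Thus neither almost minimizing $2$-varifolds nor limits of stable minimal surfaces need be branched minimal immersions, and the set where they fail to be can have positive length.
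Such a varifold also occurs as a slice of maximal mass in an optimal sweepout.
The main ingredient is a complete connected stable minimal surface of finite total curvature in Euclidean space whose limit planes are distinct and contain a common line.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a closed smooth Riemannian manifold. The min--max theory of Almgren and Pitts \cite{Alm65,Pitts} produces stationary integral varifolds of every dimension in $M$, and these varifolds are \emph{almost minimizing} in small annuli. For hypersurfaces, this property gives the same regularity as area minimization. The proof rests on a compactness theorem: a varifold limit of stable minimal hypersurfaces is as regular as a minimizer \cite{Pitts,SS}.

In higher codimension, the singular set of an area-minimizing integral current has codimension at least two \cite{Alm00}, and a two-dimensional minimizer is locally a finite sum of branched minimal disks \cite{Chang,DSS}. It is conjectured that min--max varifolds are as regular as minimizers; see the introductions of \cite{CZ,Ng} for recent accounts. For surfaces, the two theorems of the hypersurface theory become the following questions.
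\begin{enumerate}[label=\textup{(Q\arabic*)},leftmargin=3em]
\item Is an almost minimizing stationary integral $2$-varifold locally a finite sum of branched minimal disks?
\item Is this true of a varifold limit of closed embedded stable minimal surfaces?
\end{enumerate}
We prove that both answers are negative when $n$ is large. The conclusion can fail on a set of positive length, even if the varifold is almost minimizing in the whole manifold.

\subsection{Main results}

We use a notion of singularity that disregards branch points, multiplicity, and intersections of smooth sheets.

\begin{definition}
The \emph{essential singular set} $\Sing V$ of a stationary integral $2$-varifold $V$ consists of the points of $\spt\|V\|$ that have no neighborhood in which $V$ agrees with a finite sum of varifolds induced by branched minimal immersions of disks.
\end{definition}

\begin{theorem}\label{thm:main}
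There is an integer $n_0$ with the following property. Let $M$ be a closed smooth manifold of dimension $n\ge n_0$, and let $K\subset\R/\Z$ be nonempty, closed, and nowhere dense. There are a smooth metric on $M$, a smooth embedding $\R/\Z\subset M$, and closed connected oriented embedded strictly stable minimal surfaces $\Sigma_i$, all contained in one closed coordinate ball, such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item The varifolds $|\Sigma_i|$ converge to a stationary integral varifold $V$ that is almost minimizing in $M$.
\item We have $V=|\Sigma|$, where $\Sigma$ is a smooth properly embedded stable minimal surface in $M\setminus K$.
\item The surface $\Sigma$ has infinite genus in every neighborhood of every point of $K$, and $\Sing V=K$.
\end{enumerate}
\end{theorem}

If $K$ is a Cantor set of positive measure, then $\mathcal H^1(\Sing V)>0$. If $K$ is a point, we obtain an embedded stable minimal surface of finite area with an isolated singularity of infinite genus. In three-manifolds, isolated singularities of such surfaces are removable \cite{GL,MPR}.

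The \emph{width} of a flat-continuous loop of integral $2$-cycles based at zero is the infimum, over homotopic loops, of the supremum of the mass.

\begin{corollary}\label{cor:sweepout}
Let $n\ge n_0$ and let $K$ be as above. There are a smooth metric on $S^n\times S^3$ and a homotopically nontrivial loop of integral $2$-cycles whose maximal mass equals its width, such that one slice of maximal mass induces a stationary almost minimizing varifold whose essential singular set is a smoothly embedded copy of $K$.
\end{corollary}

The regularity conjecture is therefore false as a statement about every almost minimizing varifold in the critical set, which is the form in which it holds for hypersurfaces. Our loop also has a smooth slice of maximal mass. We do not decide whether each width is realized by \emph{some} branched minimal surface. Nor do we decide (Q1) and (Q2) in low codimension or for analytic metrics.

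Theorem~\ref{thm:main} is based on a new Euclidean example.

\begin{theorem}\label{thm:model}
For large $n$ there is a complete connected oriented stable minimal immersion into $\R^n$, of finite total curvature, with $q\ge2$ ends of multiplicity one, whose $q$ limit planes are distinct and contain a common line.
\end{theorem}

\subsection{Related work}

Simon \cite{Simon} prescribed the singular sets of stable minimal hypersurfaces in smooth metrics, and Liu \cite{Liu} did so for area-minimizing currents of higher codimension. Those singular sets have codimension at least seven and two, respectively. The closest predecessors of Theorem~\ref{thm:main} are the stationary varifolds with infinite topology at a point constructed by De~Lellis, Hirsch, and Spolaor \cite{DHS} and by the same authors with Lihn \cite{DHLS}. The latter paper treats immersed hypersurfaces of dimension at least three in smooth metrics and announces a two-dimensional example. Stability is not asserted for these smooth-metric examples. We follow these papers in inserting small copies of a Euclidean model and correcting the metric. The new task is to keep every approximating surface stable.

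In the positive direction, the preprint \cite{OA} bounds the dimension of the singular set of a stationary integral $k$-varifold in Euclidean space by $k-1$. Min--max constructions with parametrized surfaces of bounded genus do give branched minimal immersions \cite{PR,CZ,Ng}.

Micallef \cite{Mic} proved that a complete oriented stable minimal surface of finite total curvature in $\R^n$ is holomorphic if $n=4$ or if the genus is zero; see \cite{FS,ST} for further results. Arezzo, Micallef, and Pirola \cite{AMP} obtained nonholomorphic stable examples by deforming holomorphic curves. Distinct complex lines never share a real line, so the surface of Theorem~\ref{thm:model} is not holomorphic either.

\subsection{Proof strategy and organization}

We join $q$ smooth sheets by small handles at infinitely many common points. Where these points accumulate, the tangent planes of the sheets must share a line. This is the reason for Theorem~\ref{thm:model}.

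Section~\ref{sec:prelim} reduces stability to the positivity of a quadratic form on Beltrami differentials. Section~\ref{sec:curve} constructs a holomorphic curve in a complex torus that remains infinitesimally rigid after twisting by any character of the torus. In Section~\ref{sec:model} we attach one planar end to each period cell of this curve. We then bend a large finite cover of the torus so that it closes up in Euclidean space, and balance the bending forces by small logarithmic terms at the ends. One direction of the ends is orthogonal to the torus and is not bent; it becomes the common line. Twisted rigidity controls short-wave deformations, and bending at many separated frequencies controls long-wave deformations. Section~\ref{sec:gluing} carries out the gluing and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:sweepout}.

\section{Almost minimization and stability}\label{sec:prelim}

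Currents have integer coefficients. We write $\Mass$ for mass, $\Flat$ for the flat norm, and $|T|$ for the varifold of $T$. A closed immersed minimal surface is \emph{strictly stable} if its second variation is positive definite on normal fields. This is an open condition in the smooth topology on pairs consisting of a metric and a minimal immersion.

\begin{definition}
A $2$-varifold $V$ is \emph{almost minimizing in $M$} if for every $\eps>0$ there are $\delta>0$ and an integral cycle $T$, with $|T|$ within varifold distance $\eps$ of $V$, such that every finite sequence of cycles $T=T_0,\dots,T_l$ with
\[
 \Flat(T_j-T_{j-1})\le\delta,\qquad \Mass(T_j)\le\Mass(T)+\delta
\]
satisfies $\Mass(T_l)\ge\Mass(T)-\eps$.
\end{definition}

This is the condition of \cite[3.1]{Pitts} with no restriction on supports. It implies almost minimization in every open set. The barrier argument in the next lemma is the one used by Zhang and Zhu in \cite[Proposition~4.8]{ZZ}.

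\begin{lemma}\label{lem:am}
A varifold limit of closed oriented embedded strictly stable minimal surfaces in $(M,g)$ is almost minimizing in $M$.
\end{lemma}

\begin{proof}
Let $T$ be the cycle of one of the surfaces. Inauen and Marchese \cite[Theorem~1.1]{IM}, extending \cite{White}, prove that there are $c,\rho>0$ with
\[
 \Mass(S)\ge\Mass(T)+c\,\Flat(S-T)^2
\]
for every integral cycle $S$ homologous to $T$ with $\Flat(S-T)\le\rho$. The homology condition is automatic for small $\rho$. Take $\delta<\min\{\rho/2,c\rho^2/4\}$. In a sequence as in the definition, the first term at flat distance at least $\rho/2$ from $T$ would have mass greater than $\Mass(T)+\delta$. So there is no such term, and $\Mass(T_l)\ge\Mass(T)$.
\end{proof}

On a compact Riemann surface we use the Hermitian product $\langle\alpha,\beta\rangle=\int\alpha\wedge*\bar\beta$ of one-forms. For smooth sections $F,F'$ of a flat unitary line bundle, Stokes' theorem gives
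\begin{equation}\label{eq:stokes}
 \langle dF,dF'\rangle=2\langle\partial F,\partial F'\rangle=2\langle\dbar F,\dbar F'\rangle.
\end{equation}
Thus the orthogonal projection $P$ onto exact forms sends both $\partial F$ and $\dbar F$ to $\frac12dF$.

Let $\wC$ be a compact connected Riemann surface and $\wE=E_1+\dots+E_q$ a sum of distinct points. A conformal minimal immersion $X\colon\wC\setminus\wE\to\R^n$ has \emph{simple ends} if $\omega=\partial X$ has a pole of order exactly two at each $E_j$. It is then complete with finite total curvature, and its normal bundle extends smoothly to $\wC$. The $j$th end is a graph of at most logarithmic growth over an exterior domain in the limit tangent plane $P_j$, which we take through the origin. The second variation
\[
 I_X(s)=\int|\nabla^\perp s|^2-|(ds)^\top|^2
\]
is conformally invariant and extends to an elliptic form with smooth coefficients on $\wC$. Its kernel contains the normal part $e^\perp$ of every $e\in\R^n$.

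\begin{definition}
The immersion $X$ is \emph{nondegenerately stable} if $I_X\ge0$ on $W^{1,2}$ normal fields over $\wC$, with equality only for the fields $e^\perp$.
\end{definition}

Let $\mu\in\Omega^{0,1}(T_{\wC}(-2\wE))$. Thus $\mu$ is a Beltrami differential that equals $w^2$ times a smooth one in a coordinate $w$ centered at an end. Put $\m\theta=\mu\theta^{1,0}+\bar\mu\theta^{0,1}$ for a one-form $\theta$. Then $\m\,dX$ is smooth on $\wC$, and we set
\begin{equation}\label{eq:QX}
 Q_X(\mu)=\|\m\,dX\|^2-2\|P\m\,dX\|^2 .
\end{equation}
The following criterion is a form of the known comparison between the second variations of area and energy; compare \cite{EM}.

\begin{lemma}\label{lem:criterion}
Let $\cS$ be a complement of the image of $\dbar$ in $\Omega^{0,1}(T_{\wC}(-2\wE))$. If $Q_X$ is positive definite on $\cS$, then $X$ is nondegenerately stable. The same holds for $X$ regarded as a map into any larger Euclidean space.
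\end{lemma}

\begin{proof}
For smooth $v\colon\wC\to\R^n$ put
\[
 \mathcal Q(v,\mu)=\|dv\|^2-4\langle\m\,dX,dv\rangle+2\|\m\,dX\|^2
 =\|dv-2P\m\,dX\|^2+2Q_X(\mu).
\]
Let $Y$ be a smooth section of $T_{\wC}(-2\wE)$. Then $F=Y\omega$ is smooth, and $v_Y=F+\bar F$ is tangential. We claim that $(v,\mu)=(v_Y,\dbar Y)$ lies in the kernel of $\mathcal Q$. Its pairing with $(v',\mu')$ is
\[
 \langle dv-2\m\,dX,dv'\rangle-2\langle dv-\m\,dX,\m'dX\rangle,
 \qquad \m\,dX=\dbar F+\partial\bar F .
\]
The first term vanishes by \eqref{eq:stokes}. The second vanishes pointwise, because $\omega\cdot\omega=0$ implies $\omega\cdot\partial F=0$.

Now let $s$ be a smooth normal field on $\wC$. Since $\dbar s\cdot\omega=0$, we have $(\dbar s)^\top=\mu_s\omega$ with $\mu_s\in\Omega^{0,1}(T_{\wC}(-2\wE))$. Then $\m_s\,dX=(ds)^\top$, so $I_X(s)=\mathcal Q(s,\mu_s)$. Writing $\mu_s=\mu+\dbar Y$ with $\mu\in\cS$, we get
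\[
 I_X(s)=\mathcal Q(s-v_Y,\mu)\ge2Q_X(\mu)\ge0 .
\]
If $I_X(s)=0$, then $\mu=0$ and $s-v_Y$ is a constant $e$, so $s=e^\perp$. Density and elliptic regularity extend both conclusions to $W^{1,2}$. Adding zero components to $X$ does not change $Q_X$.
\end{proof}

\section{A curve with twisted rigidity}\label{sec:curve}

For a real harmonic one-form $\xi$ on a compact Riemann surface $C$, let $L_\xi$ be the trivial Hermitian line bundle with the flat connection $d_\xi=d+i\xi$ and the holomorphic structure $\dbar_\xi$. We write $K_C$ for the canonical bundle and $\cA\cdot W$ for the span of the products of two spaces of sections.

\begin{proposition}\label{prop:curve}
There are a compact connected Riemann surface $C$ and a $*$-invariant space $H$ of real harmonic one-forms, with $\dim H>6$, such that the forms in $H$ with periods in $2\pi\Z$ are a lattice $\Lambda$ of full rank, and $\cA=\{\xi^{1,0}:\xi\in H\}$ has the following properties.
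\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item The space $\cA$ generates the $2$-jets of $K_C$ at every point, and $\cA\cdot\cA=H^0(K_C^2)$.
\item Suppose that either $L=L_\xi$ and $W=H^0(K_CL)$ with $\xi\in H\setminus\Lambda$, or $L=\cO$ and $W=\{\omega\in H^0(K_C):\omega\perp\xi\}$ with $\xi\in H\setminus\{0\}$. Then $W$ generates the $1$-jets of $K_CL$ at every point, and $\cA\cdot W=H^0(K_C^2L)$.
\end{enumerate}
\end{proposition}

We first prove a multiplication lemma. It is a twisted version of the fact that deformations of rank below the Clifford index are supported on small divisors, and we follow the method of \cite[Theorem~5.1]{CFP}.

\begin{lemma}\label{lem:mult}
Let $C$ have genus $\mathsf g$. Suppose that $\cA\subset H^0(K_C)$ has codimension at most $6$ and maps onto $H^0(K_C|_D)$ for every effective divisor $D$ of degree at most $30$. If $\deg L=0$ and $W\subset H^0(K_CL)$ is base point free with $\dim W\ge\mathsf g-6$, then $\cA\cdot W=H^0(K_C^2L)$.
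\end{lemma}

\begin{proof}
The hypothesis gives $\mathsf g\ge30$, and by Riemann--Roch the gonality exceeds $30$. The Clifford index is at least the gonality minus three \cite{CM}. Hence
\begin{equation}\label{eq:cliff}
 \deg F-2h^0(F)+2\ge28
\end{equation}
for every line bundle $F$ with $h^0(F)\ge2$ and $h^1(F)\ge2$.

Let $\lambda\in H^0(K_C^2L)^*=\operatorname{Ext}^1(K_CL,\cO)$ vanish on $\cA\cdot W$, and let $0\to\cO\to\cE\to K_CL\to0$ be the corresponding extension. Its coboundary maps $W$ into the annihilator of $\cA$ in $H^0(K_C)^*$. Therefore $h^0(\cE)\ge1+\dim W-6\ge\mathsf g-11$.

By Nagata's theorem \cite{Nag}, the rank two bundle $\cE$ has a line subbundle of degree at least $(\deg\cE-\mathsf g)/2=(\mathsf g-2)/2$. Having positive degree, it maps nontrivially to $K_CL$. So it equals $K_CL(-D)$, with $D$ effective of degree $d\le(3\mathsf g-2)/2$, and the quotient is $\cO(D)$. The extension splits over $K_CL(-D)$, which means that $\lambda$ vanishes on $H^0(K_C^2L(-D))$. Riemann--Roch gives
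\[
 \mathsf g-11\le h^0(K_CL(-D))+h^0(\cO(D))
 =\mathsf g-1-d+h^0(L^{-1}(D))+h^0(\cO(D)).
\]
Let $F$ be whichever of $L^{-1}(D)$ and $\cO(D)$ has more sections. Then $d\le2h^0(F)+10$, and
\[
 h^1(F)=h^0(F)-d+\mathsf g-1\ge\mathsf g-6-d/2\ge(\mathsf g-22)/4\ge2 .
\]
By \eqref{eq:cliff}, $h^0(F)=1$, so $d\le12$. Choose $\omega\in W$ with no zero on $D$. Then $H^0(K_C^2L)=\cA\,\omega+H^0(K_C^2L(-D))$, and $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
Let $C_0$ be a smooth plane quartic and $S=C_0\times C_0$. Take a smooth curve $C\subset S$ in a multiple of an ample class so large that $H^0(K_S(C))$ separates all subschemes of length at most $30$. Let $\pi_1,\pi_2\colon C\to C_0$ be the projections, and put
\[
 \cB=\pi_1^*H^0(K_{C_0})+\pi_2^*H^0(K_{C_0}),\qquad\dim\cB\le6 .
\]
Let $H$ consist of the real harmonic forms orthogonal to $\cB$. It is $*$-invariant. It is also the annihilator of $\sum_l\pi_l^*H^1(C_0;\R)$ under the intersection pairing, so $\Lambda$ has full rank. We have $\cA=\cB^\perp\subset H^0(K_C)$.

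By Stokes' theorem, the residue along $C$ of a section of $K_S(C)$ is orthogonal to the restriction of every holomorphic one-form on $S$. Thus $\cA$ contains the image of $H^0(K_S(C))$ under $K_S(C)|_C\cong K_C$, and satisfies the hypothesis of Lemma~\ref{lem:mult}. In particular $\dim H\ge60$. Taking $W=\cA$ proves (i).

In (ii) we have $\dim W\ge\mathsf g-1$, so by the lemma it suffices to prove the assertion about jets. If $L=\cO$, then $W\supset\cB$. The space $\cB$ generates $1$-jets, because $K_{C_0}$ is very ample and at each point one of the $\pi_l$ is unramified.

If $L=L_\xi$, it suffices by Serre duality to show that $H^0(L^{-1}(2x))=0$ for all $x\in C$. Otherwise $L^{-1}\cong\cO(D-2x)$ with $D$ effective. The differential of the norm homomorphism $\operatorname{Pic}^0(C)\to\operatorname{Pic}^0(C_0)$ of $\pi_l$ is dual to $\pi_l^*$ on holomorphic forms, so it annihilates $\xi^{0,1}$. Hence the norm of $L$ is trivial, and $\pi_{l*}D$ is linearly equivalent to $2\pi_l(x)$. As $C_0$ is not hyperelliptic, these two divisors are equal for $l=1,2$. Thus $D=2x$, and $L$ is holomorphically trivial. A holomorphically trivial flat unitary line bundle has trivial holonomy, contrary to $\xi\notin\Lambda$.
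\end{proof}

\section{Stable surfaces whose ends share a line}\label{sec:model}

We prove Theorem~\ref{thm:model} in a form that also allows the limit planes to be tilted.

\begin{proposition}\label{prop:model}
There are a compact connected Riemann surface $\wC$ of positive genus, $q\ge2$ points $E_j\in\wC$, and nondegenerately stable minimal immersions $X_\phi\colon\wC\setminus\wE\to\R^n$, defined for small $|\phi|$, with simple ends and oriented limit planes
\[
 P_j(\phi)=\operatorname{span}\bigl(U+\phi U_j,\ V_j(\phi)\bigr).
\]
Here $V_j$ is continuous in $\phi$, and $U,U_1,\dots,U_q,V_1(0),\dots,V_q(0)$ are linearly independent. The dimension $n$ may be increased at will.
\end{proposition}

Fix $C,H,\Lambda,\cA$ as in Proposition~\ref{prop:curve}, a point $E\in C$, and Hermitian metrics on $T_C$ and $T_C(-2E)$. Let $w$ be a coordinate centered at $E$, and put $z=1/w=x+iy$. Let $h=h_1+ih_2$ be a harmonic function on $C\setminus\{E\}$ such that $h-z$ is smooth near $E$. It exists and is unique up to a constant.

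\subsection{The periodic second variation}

We decompose the second variation into Bloch waves, as in the stability theory of periodic elastic media \cite{GMT}. For $\xi\in H$, let $P_\xi$ and $\Pi_\xi$ be the orthogonal projections onto the $d_\xi$-exact and the $d_\xi$-harmonic one-forms. Let $\cS_\xi$ be the orthogonal complement of the image of $\dbar_\xi$ in $\Omega^{0,1}(T_C(-2E))$. Since $T_C(-2E)$ has negative degree, $\dbar_\xi$ is injective, and the $\cS_\xi$ form a smooth vector bundle of finite rank. For
\[
 \m=(\mu,\bar\nu)\in\cM_\xi:=\cS_\xi\oplus\overline{\cS_{-\xi}}
\]
put $\m\theta=\mu\theta^{1,0}+\bar\nu\theta^{0,1}$.

The projection $P_\xi$ is norm continuous on $H\setminus\Lambda$, where $d_\xi$ is injective with closed range. For small $\xi\ne0$, its range is the range of $(F,c)\mapsto d_\xi F+c\,\xi/\|\xi\|$, where $F\in W^{1,2}$ has mean zero and $c\in\C$. If $\xi\to0$ and $\xi/\|\xi\|\to v$, this operator converges to an injective operator with closed range. Hence
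\[
 P_\xi\longrightarrow P_{[v]}:=P_0+\langle\,\cdot\,,v\rangle v
\]
in norm. Put $\cM_{[v]}=\cM_0$, and let $\Pi_{[v]}$ be the projection onto the untwisted harmonic forms orthogonal to $v$ and $*v$.

Let $\cD$ be the closed Voronoi cell of $\Lambda$ about $0$. Let $\widetilde\cD$ be the compact space obtained from $\cD$ by replacing $0$ with the sphere of directions $[v]$, $\|v\|=1$. For $\tau\in H$ or $\tau=[v]$, define
\[
 Q_\tau(\m;\theta)=\|\m\theta\|^2-2\|P_\tau\m\theta\|^2 .
\]
For fixed $\theta$ this is continuous on the bundle $\cM$ over $\widetilde\cD$. Also $Q_0\ge Q_{[v]}$. For a real symmetric tensor $G=\sum a_l\theta_l^2$ with $\theta_l\in H\oplus\R\,dh_1\oplus\R\,dh_2$, put
\[
 Q_\tau(\m;G)=\sum a_lQ_\tau(\m;\theta_l),\qquad
 \Hopf(G)=\sum a_l(\theta_l^{1,0})^2 .
\]
Let $G^0\in\Sym^2H$ be the sum of the squares of an orthonormal basis. Since $H$ is $*$-invariant, $\Hopf(G^0)=0$.

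\begin{lemma}\label{lem:periodic}
There are $b_0\in H$ and $\gamma_0\in\Sym^2H$ such that
\[
 G^1=dh_1^2+(dh_2+b_0)^2+\gamma_0
\]
satisfies $\Hopf(G^1)=0$ and has the following property. For $\tau\in\widetilde\cD$ and $0\ne\m\in\cM_\tau$ we have $Q_\tau(\m;G^0)\ge0$, and if equality holds then $Q_\tau(\m;G^1)>0$.
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1: The choice of $G^1$.}\enspace
For $b_0\in H$ write $\vartheta_0=dh+ib_0=\eta_0+\bar\rho_0$, with $\eta_0,\rho_0$ of type $(1,0)$. Then $\eta_0$ is meromorphic with a double pole at $E$, and $\rho_0=\partial\bar h-ib_0^{1,0}$ is holomorphic on $C$. By Proposition~\ref{prop:curve}(i), we can choose $b_0$ so that $\rho_0$ vanishes to order at least three at $E$. Then
\[
 \Hopf\bigl(dh_1^2+(dh_2+b_0)^2\bigr)=\eta_0\rho_0\in H^0(K_C^2).
\]
The real span of the squares of elements of the complex space $\cA$ is $\cA\cdot\cA$. Thus $\Hopf$ maps $\Sym^2H$ onto $H^0(K_C^2)$, and we can choose $\gamma_0$ with $\Hopf(G^1)=0$.

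Write $\gamma_0=\sum_{l\ge1}a_l\vartheta_l^2$ with $\vartheta_l\in H$, and set $a_0=1$ and $\eta_l=\rho_l=\vartheta_l^{1,0}$ for $l\ge1$. Then
\begin{equation}\label{eq:G1}
 G^1=\sum_{l\ge0}a_l\bigl((\re\vartheta_l)^2+(\im\vartheta_l)^2\bigr),
 \qquad \sum_{l\ge0}a_l\eta_l\rho_l=0 .
\end{equation}

\noindent\textbf{Step 2: The null space for $G^0$.}\enspace
Let $\xi\in\cD$ be the point below $\tau$. Let $\alpha,\alpha'$ be smooth forms of types $(0,1)$ and $(1,0)$, with Hodge decompositions $\alpha=\Pi_\xi\alpha+\dbar_\xi F$ and $\alpha'=\Pi_\xi\alpha'+\partial_\xi F'$. Suppose that $\Pi_\xi\alpha=0$ or $\Pi_\xi\alpha'=0$. Then
\begin{equation}\label{eq:hodge}
 \|\alpha+\alpha'\|^2-2\|P_\tau(\alpha+\alpha')\|^2
 =\|\Pi_\tau\alpha\|^2+\|\Pi_\tau\alpha'\|^2-\re\langle d_\xi F,d_\xi F'\rangle .
\end{equation}
For $\tau=\xi$ this follows from \eqref{eq:stokes}. For $\tau=[v]$ we also use that $|\langle\beta,v\rangle|=|\langle\beta,*v\rangle|$ when $\beta$ has pure type.

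Let $(\alpha_a)$ be a unitary basis of $\cA$. The number $Q_\tau(\m;G^0)$ is the trace of a Hermitian form on $H\otimes\C$. Computing it in the basis $(\alpha_a,\bar\alpha_a)$ gives
\begin{equation}\label{eq:G0}
 Q_\tau(\m;G^0)=\sum_a\bigl(\|\Pi_\tau(\mu\alpha_a)\|^2+\|\Pi_\tau(\bar\nu\bar\alpha_a)\|^2\bigr)\ge0 .
\end{equation}
This formula also holds for $\tau=0$.

The $(0,1)$-forms in the range of $\Pi_\tau$ are the conjugates of the elements of a space $W\subset H^0(K_CL_{-\xi})$ as in Proposition~\ref{prop:curve}(ii). If \eqref{eq:G0} vanishes, then $\mu$ annihilates $\cA\cdot W=H^0(K_C^2L_{-\xi})$. The same argument applies to $\nu$, with $\xi$ replaced by $-\xi$. By Serre duality,
\[
 \mu=\dbar_\xi Y,\qquad\nu=\dbar_{-\xi}Z
\]
for smooth sections $Y$ of $T_CL_\xi$ and $Z$ of $T_CL_{-\xi}$. They need not vanish at $E$.

\noindent\textbf{Step 3: Positivity on the null space.}\enspace
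Let $\m$ be such a null vector. For $\vartheta=\eta+\bar\rho$ one of the forms $\vartheta_l$, we have
\[
 \m\vartheta=\mu\eta+\partial_\xi\overline{Z\rho},\qquad
 \m\bar\vartheta=\dbar_\xi(Y\rho)+\bar\nu\bar\eta .
\]
Apply \eqref{eq:hodge} and \eqref{eq:stokes}. In local flat frames and a local coordinate $w$ with area element $dA$, this gives
\begin{align*}
 Q_\tau(\m;\re\vartheta)+Q_\tau(\m;\im\vartheta)
 &=\tfrac12Q_\tau(\m;\vartheta)+\tfrac12Q_\tau(\m;\bar\vartheta)\\
 &=\tfrac12\|\Pi_\tau(\mu\eta)\|^2+\tfrac12\|\Pi_\tau(\bar\nu\bar\eta)\|^2\\
 &\quad-2\re\int\eta\,\bigl[Y_{\bar w}(Z\rho)_w+Z_{\bar w}(Y\rho)_w\bigr]\,dA .
\end{align*}
Sum with the weights $a_l$. By \eqref{eq:G1}, the last integrands add up to $\Psi\,(YZ)_{\bar w}$, where $\Psi=\sum a_l\eta_l(\rho_l)_w$. The identity $\sum a_l\eta_l\rho_l=0$ also shows that $\Psi$ transforms as a cubic differential. It is holomorphic, even at $E$, because $\rho_0$ has a triple zero there. Hence $\Psi YZ$ is a smooth untwisted $(1,0)$-form, and the total integral vanishes by Stokes' theorem. For $l\ge1$ the forms $\mu\eta_l$ and $\bar\nu\bar\eta_l$ have no harmonic part. Therefore
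\[
 Q_\tau(\m;G^1)=\tfrac12\|\Pi_\tau(\mu\eta_0)\|^2+\tfrac12\|\Pi_\tau(\bar\nu\bar\eta_0)\|^2 .
\]
If this vanishes, then $\mu$ annihilates $\eta_0W+H^0(K_C^2L_{-\xi})$. Since $W$ generates $1$-jets at $E$, this space is $H^0(K_C^2L_{-\xi}(2E))$, which is dual to $\cS_\xi$. So $\mu=0$, and likewise $\nu=0$.
\end{proof}

\subsection{The bending frequencies}

Write $\hat k=k/\|k\|$. Choose a finite set $\Xi\subset\Lambda\setminus\{0\}$ and weights $c_k^0>0$ such that the tensors $\hat k^2$ span $\Sym^2H$ and
\begin{equation}\label{eq:design}
 \sum_{k\in\Xi}c_k^0\,\hat k^2=G^0,\qquad
 \sum_{k\in\Xi}c_k^0\,|\sigma(\hat k,\hat k)|^2\le\tfrac14|\sigma|^2
\end{equation}
for all complex-valued traceless symmetric forms $\sigma$ on $H$. Here $|\sigma|$ is the Hilbert--Schmidt norm. To see that this is possible, note that the uniform measure of mass $\dim H$ on the unit sphere satisfies \eqref{eq:design} with the constant $2/(\dim H+2)<1/4$. Give small weights to a fixed set of lattice directions whose squares span $\Sym^2H$. The rest of $G^0$ is the second moment of a nearly uniform measure. Approximate that measure by one supported on finitely many lattice directions, and absorb the error into the first weights.

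Choose affine functions $c_k(\gamma)$ on $\Sym^2H$ with $c_k(G^0)=c_k^0$ and $\sum c_k(\gamma)\hat k^2=\gamma$. For $\delta\ge0$ and a parameter $p=(\gamma,b)\in\Sym^2H\times H$ near $(G^0,0)$, put
\[
 t_k=\langle\gamma^{-1}b,\hat k\rangle,\qquad
 \theta_k=\hat k+t_k\,dh_2,\qquad
 \delta'=\delta-\sum c_kt_k^2 .
\]
Here $\gamma$ is viewed as an endomorphism of $H$. Then $\sum c_kt_k\hat k=b$, so
\begin{equation}\label{eq:Gp}
 G(p):=\delta\,dh_1^2+\delta'dh_2^2+\sum c_k\theta_k^2
 =\gamma+2b\,dh_2+\delta(dh_1^2+dh_2^2).
\end{equation}
At $p_\delta=(G^0+\delta(\gamma_0+b_0^2),\delta b_0)$ we have $G(p_\delta)=G^0+\delta G^1$. For small $\delta>0$, all $c_k$ and $\delta'=\delta-O(\delta^2)$ are positive at $p_\delta$.

\begin{lemma}\label{lem:longwave}
There are a small $\delta>0$, an integer $R$, and $c>0$ such that, at $p=p_\delta$,
\begin{equation}\label{eq:longwave}
 \frac1R\sum_{r=1}^R\Bigl[\delta\,Q_\xi(\m;dh_1)+\delta'Q_\xi(\m;dh_2)
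 +\sum_{k\in\Xi}c_k\,Q_{\xi+\eps R^rk}(\m;\theta_k)\Bigr]\ge c
\end{equation}
for all sufficiently small $\eps>0$, all $\xi\in\cD$, and all unit vectors $\m\in\cM_\xi$.
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1: The choice of $\delta$.}\enspace
We use an elementary fact. If $f_0\ge0$ and $f_1$ are continuous on a compact space and $f_1>0$ on $\{f_0=0\}$, then $f_0+\delta f_1+O(\delta^2)$ is positive for small $\delta>0$. By Lemma~\ref{lem:periodic}, it applies to $Q_\tau(\m;G(p_\delta))$ on the unit sphere bundle of $\cM$ over $\widetilde\cD$.

We claim that it also applies, for unit $v\in H$ and unit $\m\in\cM_0$, to
\begin{align*}
 \widetilde Q_v(\m)&=\delta\,Q_{[v]}(\m;dh_1)+\delta'Q_{[v]}(\m;dh_2)+\sum c_kQ_{[\hat k]}(\m;\theta_k)\\
 &=Q_{[v]}(\m;G(p_\delta))+2\sum c_k\bigl(|\langle\m\theta_k,v\rangle|^2-|\langle\m\theta_k,\hat k\rangle|^2\bigr).
\end{align*}
The form $\sigma(\alpha,\beta)=\langle\m\alpha,\beta\rangle$ on $H$ is symmetric. It is traceless because $\m$ anticommutes with $*$. By \eqref{eq:G0}, $|\sigma|^2\le Q_0(\m;G^0)$. Hence \eqref{eq:design} gives, at $\delta=0$,
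\[
 \widetilde Q_v(\m)=Q_0(\m;G^0)-2\sum c_k^0|\sigma(\hat k,\hat k)|^2\ge\tfrac12Q_0(\m;G^0)\ge0 .
\]
Where this vanishes, we have $\sigma=0$ and $Q_{[v]}(\m;G^0)=0$. At such a point the products $\langle\m\theta_k,v\rangle$ and $\langle\m\theta_k,\hat k\rangle$ are $O(\delta)$. So the derivative of $\widetilde Q_v(\m)$ at $\delta=0$ is $Q_{[v]}(\m;G^1)>0$, which proves the claim.

We can thus fix $\delta>0$ and $c>0$ with $Q_\tau(\m;G(p_\delta))\ge3c$ and $\widetilde Q_v(\m)\ge3c$ on unit vectors.

\noindent\textbf{Step 2: The choice of $R$.}\enspace
Suppose that \eqref{eq:longwave} fails along a sequence with $\eps\to0$. We may assume that $\xi\to\xi_\infty$ and $\m\to\m_\infty$. If $\xi_\infty\ne0$, the left side converges to $Q_{\xi_\infty}(\m_\infty;G(p_\delta))\ge3c$, a contradiction.

Let $\xi_\infty=0$, and let $v$ be the direction of $\xi$, chosen arbitrarily if $\xi=0$. If $\|\xi\|\ge\eps R^{r+1/2}$, the direction of $\xi+\eps R^rk$ is $v+O(R^{-1/2})$. The $r$th bracket is then at least
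\[
 Q_{[v]}(\m_\infty;G(p_\delta))-O(R^{-1/2})-o(1).
\]
If $\|\xi\|\le\eps R^{r-1/2}$, that direction is $\hat k+O(R^{-1/2})$, and the bracket is at least $\widetilde Q_v(\m_\infty)-O(R^{-1/2})-o(1)$. At most one $r$ satisfies neither condition, and its bracket is bounded. The left side of \eqref{eq:longwave} is therefore at least $3c-O(R^{-1/2})-o(1)$, with implied constant independent of $R$ and of the sequence. This is a contradiction once $R$ is fixed large enough.
\end{proof}

\subsection{Closing the periods}

The forms $\theta_k$ are not exact. We approximate them by exact forms with values in nearly trivial flat bundles.

\begin{lemma}\label{lem:rotate}
Let $v\in H$ have norm one. For small $\eps>0$ and $t\in\R$ there is a harmonic section $u$ of $L_{\eps v}$ on $C\setminus\{E\}$, affine in $t$, with the following properties. In the flat frame that equals $1$ at $E$, the function $u-ty-ia\log|z|$ is smooth near $E$ for some real $a$. As $\eps\to0$, the form $d_{\eps v}u-v-t\,dh_2$ tends to zero uniformly on compact subsets of $C\setminus\{E\}$, and it is bounded by $o(1)|w|^{-2}$ near $E$.
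\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff in the coordinate disk with $\chi=1$ near $E$, and let $\varphi=\int_Ev$ there. On $C\setminus\{E\}$ put $f_1=\Delta(\chi y)$ and $f_2=\Delta(\chi\log|z|)$. These real functions vanish near $E$, and $\int f_1=0\ne\int f_2$. Define $a_1\in\R$ by $t\int\varphi f_1-a_1\int f_2=1$.

Since $v$ is coclosed, the Laplacian of $L_{\eps v}$ is $\Delta_\eps=\Delta+2i\eps\,v\cdot\nabla-\eps^2|v|^2$. It is invertible for small $\eps>0$. Hence there is a unique harmonic section of the form
\[
 u=e^{-i\eps\varphi}\chi\,(ty+i\eps a_1\log|z|)+\frac A{i\eps}+u_1,
\]
with $A\in\C$ and $u_1$ smooth of mean zero. It is affine in $t$. The equation reads
\[
 \Delta_\eps u_1+i\eps A|v|^2=-e^{-i\eps\varphi}(tf_1+i\eps a_1f_2).
\]
Integration over $C$ gives $i\eps A-\eps^2\int|v|^2u_1=i\eps+O(\eps^2)$. Thus $A=1+O(\eps)(1+\|u_1\|_{L^2})$, and
\[
 \|\Delta u_1+tf_1\|_{L^2}=O(\eps)(1+\|u_1\|_{W^{1,2}}).
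\]
Elliptic estimates show that $A\to1$ and that $du_1\to t\,d(h_2-\chi y)$ smoothly. Since $d_{\eps v}(A/(i\eps))=Av$, the conclusion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Fix $\delta$ and $R$ as in Lemma~\ref{lem:longwave}.

\noindent\textbf{Step 1: The harmonic maps.}\enspace
Let $\eps=1/N$ for a large integer $N$. Let $\wC\to C$ be the connected finite abelian cover whose deck group $\Gamma$ has character group $\eps\Lambda/\Lambda$, and let $E_1,\dots,E_q$ be the points over $E$. For $\xi\in\eps\Lambda$, the function $\mathbf e_\xi=\exp(i\int_{E_1}\xi)$ is single valued on $\wC$.

Apply Lemma~\ref{lem:rotate} with $v=\hat k$, $t=t_k$, and $\eps R^r\|k\|$ in place of $\eps$, and multiply the result by $\mathbf e_{\eps R^rk}$. We obtain harmonic functions $u_{k,r}\colon\wC\setminus\wE\to\C$ with
\[
 du_{k,r}=\mathbf e_{\eps R^rk}\,\theta^\eps_{k,r},
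\]
where $\theta_{k,r}^\eps$ is a form on $C$ that converges to $\theta_k$ in the sense of that lemma. Let $h^j=h_1^j+ih_2^j$ be harmonic on $\wC\setminus\{E_j\}$, with $h^j-z$ smooth near $E_j$. For $p$ near $p_\delta$ and small $\phi,\psi$, define
\[
 X=\Bigl(\sqrt\delta\,h_1,\ \sqrt{\delta'+\phi^2-\psi^2}\,h_2,\
 \bigl(\sqrt{c_k/R}\;u_{k,r}\bigr)_{k,r},\ (\phi h_1^j)_j,\ (\psi h_2^j)_j\Bigr).
\]

\noindent\textbf{Step 2: Conformality.}\enspace
The Hopf differential $\partial X\cdot\partial X$ is $\Gamma$-invariant, so it descends to $C$. Near $E_j$, the function $u_{k,r}$ is a unimodular multiple of $t_ky+ia\log|z|$ plus a smooth harmonic function. As $t_k$ and $a$ are real,
\[
 \partial u_{k,r}\,\partial\bar u_{k,r}=\bigl(-\tfrac14t_k^2+O(z^{-2})\bigr)dz^2 .
\]
A real component with singular part $x$ or $y$ contributes $(\frac14+O(z^{-2}))dz^2$ or $(-\frac14+O(z^{-2}))dz^2$, respectively. The leading terms cancel by the definition of $\delta'$. So the Hopf differential is an element
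\[
 \Phi_\eps(p,\phi,\psi)\in H^0(K_C^2(2E)),
\]
and it depends smoothly on $(p,\phi,\psi)$.

Since $u_{k,r}$ is affine in $t_k$, the maps $\Phi_\eps(\,\cdot\,,0,0)$ converge in $C^1$ near $p_\delta$ to $\Hopf G(p)$. By \eqref{eq:Gp}, this limit is affine in $p$, and it vanishes at $p_\delta$. It is also surjective: varying $\gamma$ gives $H^0(K_C^2)$, and the terms $2b^{1,0}\partial h_2$ give all principal parts at $E$. Hence, for small $\eps$, there are zeros $p^\eps\to p_\delta$ of $\Phi_\eps(\,\cdot\,,0,0)$ at which the differential is onto.

The map $X$ with parameters $(p^\eps,0,0)$ is conformal and has simple ends. It is an immersion for small $\eps$. Indeed, $dh_1\ne0$ in a fixed punctured neighborhood of $E$. Elsewhere $dh_2$ and the $\theta_k$ have no common zero, because their span contains $H$.

\noindent\textbf{Step 3: Stability.}\enspace
Let $\xi$ run over representatives of $\eps\Lambda/\Lambda$ in $\cD$. For the lifted Hermitian metrics, the orthogonal complement of the image of $\dbar$ in $\Omega^{0,1}(T_{\wC}(-2\wE))$ is $\cS=\bigoplus\mathbf e_\xi\cS_\xi$. Write $\mu\in\cS$ as
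\[
 \mu=\sum\mathbf e_\xi\mu_\xi=\sum\mathbf e_{-\xi}\nu_\xi .
\]
Then the operator in \eqref{eq:QX} is $\sum\mathbf e_\xi\m_\xi$, where $\m_\xi=(\mu_\xi,\bar\nu_\xi)\in\cM_\xi$. Distinct characters are orthogonal, and $P(\mathbf e_\zeta\alpha)=\mathbf e_\zeta P_\zeta\alpha$ for $\zeta\in\eps\Lambda$ and forms $\alpha$ on $C$. Consequently
\begin{multline*}
 \frac{Q_X(\mu)}{|\Gamma|}=\sum_\xi\Bigl[\delta\,Q_\xi(\m_\xi;dh_1)+\delta'Q_\xi(\m_\xi;dh_2)\\
 +\frac1R\sum_{k,r}c_k\,Q_{\xi+\eps R^rk}(\m_\xi;\theta_{k,r}^\eps)\Bigr].
\end{multline*}
Unit vectors of $\cM_\xi$ are uniformly bounded and uniformly $O(|w|^2)$ at $E$, and the projections have norm one. So replacing $(p^\eps,\theta_{k,r}^\eps)$ by $(p_\delta,\theta_k)$ changes each bracket by $o(1)|\m_\xi|^2$, uniformly in $\xi$. By Lemma~\ref{lem:longwave}, $Q_X$ is positive definite on $\cS$ for small $\eps$. Fix such an $\eps$.

\noindent\textbf{Step 4: The limit planes.}\enspace
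The implicit function theorem gives a smooth solution $p(\phi,\psi)$ of $\Phi_\eps=0$ with $p(0,0)=p^\eps$. For small $\phi,\psi$, the corresponding maps are minimal immersions with simple ends, and $Q_X$ remains positive definite on the finite-dimensional space $\cS$. By Lemma~\ref{lem:criterion} they are nondegenerately stable. Fix a small $\psi\ne0$ and call the resulting maps $X_\phi$. Near $E_j$,
\[
 X_\phi=x\,(U+\phi U_j)+y\,V_j(\phi)+O(\log|z|).
\]
Here $U$ spans the axis of the component $h_1$, and $U_j$ spans the axis of $h_1^j$. The vector $V_j(\phi)$ is orthogonal to these axes. Its component along the axis of $h_2^l$ is $\psi$ for $l=j$ and zero otherwise. This gives the linear independence.
\end{proof}

The immersion $X_0$ proves Theorem~\ref{thm:model}.

\section{Gluing and geometric consequences}\label{sec:gluing}

Enlarge the space $\R^n$ of Proposition~\ref{prop:model} by six dimensions. Let $Z$ be a complement of the span of $U,V_1(0),\dots,V_q(0)$ that contains the $U_j$, and choose $U_*\in Z$ independent of the $U_j$. We write a point as $xU+\sum y_jV_j(0)+v$ with $v\in Z$. After choosing a basis of $Z$, let $\T=\R^n/\Z^n$ in the coordinates $(x,y,v)$. We regard $K$ as a subset of the circle $\{y=0,\ v=0\}$.

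\begin{proposition}\label{prop:torus}
There are smooth metrics $g_i\to g_\infty$ on $\T$, converging in $C^\infty$, closed connected oriented embedded strictly stable minimal surfaces $\Sigma_i\subset(\T,g_i)$, and a properly embedded oriented surface $\Sigma\subset\T\setminus K$ of finite area, with the following properties. The oriented surfaces $\Sigma_i$ converge to $\Sigma$ smoothly and with multiplicity one on compact subsets of $\T\setminus K$, and $|\Sigma_i|\to|\Sigma|$ on $\T$. The surface $\Sigma$ has infinite genus in every neighborhood of every point of $K$.
\end{proposition}

\subsection{Two changes of metric}

For small smooth functions $f_1,\dots,f_q\colon\R/\Z\to Z$, consider the tori
\[
 S_j=\{y_l=0\text{ for }l\ne j,\ v=f_j(x)\},
\]
parametrized and oriented by $(x,y_j)$. They can be made minimal simultaneously, however they intersect.

\begin{lemma}\label{lem:sheets}
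For each metric $g$ on $\T$ there is a symmetric tensor $\kappa(g,f)$, continuous in $(g,f)$ for the $C^\infty$ topology, such that every $S_j$ is minimal for $g+\kappa(g,f)$ whenever this is a metric. It vanishes at $(x,y,v)$ if, for every $j$, the $g$-mean curvature of $S_j$ vanishes at $(x,y_j)$.
\end{lemma}

\begin{proof}
Near $S_j$, let $\rho_j=((y_l)_{l\ne j},v-f_j(x))$. The mean curvature vector satisfies $g(\mathbf H_j,\cdot)=a_j\cdot d\rho_j$ for a vector-valued function $a_j(x,y_j)$. With a fixed cutoff $\chi$ equal to one near zero, put
\[
 \kappa=\sum_j\kappa_j\,dy_j^2,\qquad
 \kappa_j=2\chi(\rho_j)\,|\nabla^{S_j}y_j|^{-2}\,a_j\cdot\rho_j ,
\]
where $|\nabla^{S_j}y_j|$ is regarded as a function of $(x,y_j)$. For $l\ne j$ the form $dy_l$ restricts to zero on $S_j$, so $\kappa_l\,dy_l^2$ does not affect the first variation of $S_j$. The function $\kappa_j$ vanishes on $S_j$. Hence the first variation along a vector field $Y$ changes by
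\[
 \frac12\int_{S_j}|\nabla^{S_j}y_j|^2\,d\kappa_j(Y)=\int_{S_j}g(\mathbf H_j,Y),
\]
and becomes zero.
\end{proof}

The next lemma inserts a model without losing strict stability.

\begin{lemma}\label{lem:insert}
Let $X\colon\wC\setminus\wE\to\R^n$ be nondegenerately stable with $q\ge2$ simple ends. Suppose that its limit planes meet pairwise only at $0$, and that its image lies in a linear subspace of codimension six. Let $S$ be a closed immersed strictly stable minimal surface, possibly disconnected, in a Riemannian $n$-manifold. Suppose that in a Euclidean ball $B$ of this manifold, $S$ is the union of the limit planes of $X$, placed through the center.

Then, after an arbitrarily $C^\infty$-small change of metric supported in $B$, there is a closed strictly stable minimal surface $S'$ that equals $S$ outside $B$. The part $S'\cap B$ is embedded, is diffeomorphic to $\wC$ minus $q$ disks, and has at most twice the area of $S\cap B$.
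\end{lemma}

\begin{proof}
\noindent\textbf{Step 1: The surfaces.}\enspace
Rescale so that $B=B_4(0)$. As $\ell\to0$, the immersions $\ell X$ converge to the union of the planes as varifolds, and smoothly away from $0$. In $B_4\setminus B_{1/2}$ they consist of $q$ disjoint graphs. Cut off these graphs in $B_3\setminus B_2$ to obtain a closed immersed surface $S_\ell$. Its mean curvature $\mathbf H$ is supported in that annulus and tends to zero smoothly. Multiply the metric by $e^{2f}$, where $f=0$ and $\nabla f=\mathbf H/2$ on $S_\ell$. We can take $f$ compactly supported in $B_4\setminus\overline B_{3/2}$ and tending to zero smoothly. Then $S_\ell$ is minimal. Let $I_\ell$ be its second variation.

Normalize the coordinate $z$ at each end so that $|X|/|z|\to1$. Let $\Omega_\ell\subset S_\ell$ be the part parametrized by $\wC$ minus the disks $\{|z|>1/\ell\}$, and let $O_\ell$ be the rest. For a fixed large $r_0$, the set $\Omega_\ell$ consists of a fixed core and $q$ necks $[0,L]\times S^1$, with $t=\log(|z|/r_0)$ and $L\to\infty$. Write $\nabla$ for the normal connection. With a smooth area form $d\widehat A$ on $\wC$, put
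\[
 \|s\|^2=\int_{S_\ell}|\nabla s|^2+\int_{\Omega_\ell}|s|^2\,d\widehat A+\int_{O_\ell}|s|^2 .
\]
The zeroth-order part of $I_\ell$ is that of $I_X$ on $\Omega_\ell$, and it converges to that of $S$ on $O_\ell$. The trace inequality at the two ends of a neck and Cauchy--Schwarz give
\begin{equation}\label{eq:neck}
 \int_{\{t\}\times S^1}|s|^2\le C_1\bigl(1+\min\{t,L-t\}\bigr)\|s\|^2,
\end{equation}
with $C_1$ independent of $\ell$.

\noindent\textbf{Step 2: Strict stability.}\enspace
Let $\chi$ equal $1$ on the core, $1-t/L$ on the necks, and $0$ on $O_\ell$. Since $e^\perp$ is a Jacobi field on $\Omega_\ell$,
\begin{equation}\label{eq:pairing}
 I_\ell(s,\chi e^\perp)=-\frac1L\int_{\text{necks}}
 \bigl(\langle\nabla_ts,e^\perp\rangle-\langle s,\nabla_te^\perp\rangle\bigr).
\end{equation}
In particular $I_\ell(\chi e^\perp)=L^{-2}\int_{\text{necks}}|e^\perp|^2$. For small $\ell$ this is positive when $e\ne0$, because $\bigcap_jP_j=0$.

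Suppose that $I_\ell$ is not positive definite along a sequence $\ell\to0$. Then there are $s_\ell$ with $\|s_\ell\|=1$ and $I_\ell(s_\ell)\le0$ that are $I_\ell$-orthogonal to all the fields $\chi e^\perp$. After passing to a subsequence, they converge weakly in $W^{1,2}_{\rm loc}$ to a field $s_{\rm in}$ on $\wC\setminus\wE$, and to a field $s_{\rm out}$ on $S$ minus the $q$ preimages of $0$. Both limits have finite $W^{1,2}$ norm by \eqref{eq:neck}, so they extend across the punctures.

On the necks $d\widehat A$ is $O(e^{-2t})$ times the cylindrical area form. Thus \eqref{eq:neck} and Rellich's theorem show that all zeroth-order integrals converge. Lower semicontinuity gives
\[
 I_X(s_{\rm in})+I_S(s_{\rm out})\le0 .
\]
Hence $s_{\rm out}=0$ and $s_{\rm in}=e^\perp$ for some $e$. For this $e$, orthogonality and \eqref{eq:pairing} yield
\[
 0=\int_{\{t=L\}}\langle s_\ell,e^\perp\rangle-\int_{\{t=0\}}\langle s_\ell,e^\perp\rangle
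 -2\int_{\text{necks}}\langle s_\ell,\nabla_te^\perp\rangle .
\]
The first term tends to zero because $s_{\rm out}=0$. Since $\nabla_te^\perp=O(e^{-t})$, \eqref{eq:neck} allows us to pass to the limit in the other two:
\[
 0=\int_{\{t=0\}}|e^\perp|^2+\int_{\{t>0\}}\partial_t|e^\perp|^2=2\pi\sum_j|e^\perp(E_j)|^2 .
\]
So $e\in\bigcap_jP_j=0$. All zeroth-order integrals then tend to zero, and $I_\ell(s_\ell)\to1$, a contradiction.

\noindent\textbf{Step 3: Embeddedness.}\enspace
Fix a small $\ell$. The affine curve $\wC\setminus\wE$ has a holomorphic embedding $F$ into $\C^3$, which we identify with the six unused directions. For $a\ne0$, the map $(\ell X,aF)$ is an injective conformal minimal immersion. Restrict it to $\{|\ell X|\le5\}$ and repeat Step~1. As $a\to0$, the surface and the metric converge smoothly to those already constructed. So strict stability persists for small $a$.
\end{proof}

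\subsection{Infinitely many handles}

\begin{proof}[Proof of Proposition~\ref{prop:torus}]
\noindent\textbf{Step 1: The sheets.}\enspace
Let $A_\phi$ be the linear map that fixes $U$ and $Z$ and sends $V_j(0)$ to $V_j(\phi)$. Let $\bar g_\phi$ be the pullback of the Euclidean metric by $A_\phi$, so that $\bar g_\phi\to\bar g_0$. In $(\R^n,\bar g_\phi)$, the immersion $A_\phi^{-1}X_\phi$ has the limit planes
\begin{equation}\label{eq:planes}
 \{y_l=0\text{ for }l\ne j,\ v=\phi xU_j\}.
\end{equation}
For small $\phi\ne0$ it satisfies the hypotheses of Lemma~\ref{lem:insert}.

Since $K$ is closed and nowhere dense, there are disjoint closed intervals $J_i\subset(\R/\Z)\setminus K$ whose midpoints $x_i$ accumulate exactly on $K$. Let $J_i'$ be the closed middle half of $J_i$, and let $\chi_i$ be a cutoff supported in $J_i$ and equal to one near $J_i'$. Let $f_*\ge0$ be smooth, with zero set $K\cup\bigcup_iJ_i'$.

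Let $S_j^0$ be the tori with $f_j=0$. Choose a smooth $\Theta\ge0$ on $\T$ that vanishes on all $S_j^0$ and near the circle $\{y=0,\ v=0\}$, and that equals $\operatorname{dist}(\cdot,S_j^0)^2$ near one point of each $S_j^0$. The $S_j^0$ are minimal and strictly stable for $(1+\Theta)\bar g_0$, since their second variation is $\int|\nabla s|^2+\nabla^2\Theta(s,s)$. Put
\begin{align*}
 f_j(x)&=jf_*(x)U_*+\sum_i\phi_i\chi_i(x)(x-x_i)U_j,\\
 g&=(1+\Theta)\Bigl(\bar g_0+\sum_i\chi_i(x)(\bar g_{\phi_i}-\bar g_0)\Bigr).
\end{align*}
Choose $f_*$ small, and choose the numbers $\phi_i\ne0$ small and tending to zero rapidly. Then $f_j$ and $g$ are smooth, and as close as we wish to $0$ and $(1+\Theta)\bar g_0$. By Lemma~\ref{lem:sheets}, the tori $S_j$ are minimal and strictly stable for $g^0=g+\kappa(g,f)$.

Two of these tori meet exactly in $K$ and at the points $o_i=(x_i,0,0)$. There are small balls $B_i\subset\{x\in J_i'\}$ about $o_i$ in which $g^0=\bar g_{\phi_i}$ and the tori are the planes \eqref{eq:planes}, translated to $o_i$. The radii of these balls are summable.

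\noindent\textbf{Step 2: The handles.}\enspace
Start from the immersed disjoint union of the $S_j$, and apply Lemma~\ref{lem:insert} successively in $B_1,B_2,\dots$. We obtain closed immersed strictly stable minimal surfaces $S^i$ for metrics $g^i$. For $i\ge1$ they are connected. They are oriented, because the orientation of $\wC$ agrees with that of $(x,y_j)$ at the $j$th end. We choose the changes of metric so small that $g^i$ converges smoothly to a metric $g_\infty$.

Let $\Sigma$ be obtained from $\bigcup_jS_j\setminus K$ by making all the replacements. The balls accumulate only on $K$, so $\Sigma$ is properly embedded in $\T\setminus K$. The areas of the pieces $\Sigma\cap B_i$ are summable. Each neighborhood of a point of $K$ contains infinitely many of these pieces, and each piece has positive genus.

\noindent\textbf{Step 3: The remaining intersections.}\enspace
Fix $i$, and let $\zeta\ge0$ be a smooth function of $x$ with zero set $J=J_1'\cup\dots\cup J_i'$. Let $f^a$ be obtained from $f$ by replacing $f_*$ with $f_*+a\zeta$, where $a>0$. Over the complement of $J$, we have $g^i=g^0$, and $S^i$ consists of the sheets $S_j$. Replace them there by the sheets of $f^a$, which are disjoint.

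The resulting surface $\Sigma_i$ is embedded. It is minimal for $g_i=g^i+\kappa(g^0,f^a)$, because the last tensor vanishes over $J$. As $a\to0$, this pair converges smoothly to $(S^i,g^i)$. So for $a=a_i$ small enough, $\Sigma_i$ is strictly stable, $g_i\to g_\infty$, and $\Sigma_i\to\Sigma$ smoothly away from $K$. Finally, $|S^i|$ and $|\Sigma|$ differ only in $\bigcup_{l>i}B_l$, where both have mass tending to zero. Hence $|\Sigma_i|\to|\Sigma|$ if the $a_i$ are small enough.
\end{proof}

\subsection{Geometric consequences}

We place the surfaces in accumulating slices of a single warped metric; compare \cite[Proposition~4.8]{ZZ}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $n_0=\dim\T+1$. Let $D$ be the closed unit ball of dimension $\dim M-\dim\T\ge1$. Choose distinct interior points $s_i\to0$ of $D\setminus\{0\}$, and cutoffs $\chi_i$ with disjoint shrinking supports and $\chi_i=1$ near $s_i$. After passing to a subsequence in Proposition~\ref{prop:torus} and choosing $b_i>0$ small, the sums
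\[
 g_s=g_\infty+\sum_i\chi_i(s)(g_i-g_\infty),\qquad
 \lambda(s)=1+\sum_ib_i\chi_i(s)|s-s_i|^2
\]
converge in $C^\infty$. Equip $\T\times D$ with the metric $\lambda(s)g_s+|ds|^2$. The surface $\Sigma_i\times\{s_i\}$ is minimal. Its second variation is the direct sum of that of $\Sigma_i$ and the form $\int|d\sigma|^2+2b_i|\sigma|^2$ on fields $\sigma$ tangent to $D$. Hence it is strictly stable.

A torus embeds in Euclidean space as a hypersurface, so $\T\times D$ embeds in a coordinate ball of $M$. Extend the metric to $M$. The varifolds $|\Sigma_i\times\{s_i\}|$ converge to $V=|\Sigma\times\{0\}|$, which is therefore stationary. Lemma~\ref{lem:am} gives (i). Smooth convergence away from $K$ shows that $\Sigma\times\{0\}$ is minimal and stable. This gives (ii) and $\Sing V\subset K$.

It remains to prove that $K\subset\Sing V$. Suppose that $V$ is a finite sum of branched minimal disks near a point of $K$. That neighborhood contains a connected open piece $\Sigma'\subset\Sigma$ of positive genus. The density of $V$ is one along $\Sigma'$. So each point of $\Sigma'$ has exactly one preimage in the disks, and this preimage is not a branch point. Hence $\Sigma'$ is diffeomorphic to an open subset of a disk, which is impossible.
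\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sweepout}]
Apply Theorem~\ref{thm:main} to $S^n$, and call the metric $g$. The oriented surface $\Sigma$ defines an integral cycle $T$, the limit of the cycles of the $\Sigma_i$, with $|T|=V$. Homotheties of the coordinate ball join $T$ to $0$ through cycles of mass at most some number $A$.

Give $S^3$ the round metric $g_\rho$ of radius $\rho$, where $4\pi\rho^2=\Mass(T)$. Choose a smooth $\lambda>0$ on $S^3$ with nondegenerate local minima of value one at points $s_i\to s_\infty$, as in the preceding proof. Decreasing $\lambda$ away from these points, we can also arrange that $\lambda\le1$ on an arc from $s_\infty$ to a point $s_*$ with $\lambda(s_*)A\le\Mass(T)$. Equip $S^n\times S^3$ with $\lambda g+g_\rho$. The surfaces $\Sigma_i\times\{s_i\}$ are minimal and strictly stable. So $|T\times\{s_\infty\}|$ is stationary and almost minimizing, and its essential singular set is $K\times\{s_\infty\}$ by the argument above.

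Consider the following loop. Go from $0$ to $T\times\{s_*\}$ by homotheties, move along the arc to $T\times\{s_\infty\}$, and return to $0$ in the same way. Then sweep out one fiber $\{o\}\times S^3$ by parallel spheres. The maximal mass is $4\pi\rho^2$, and it is attained at $T\times\{s_\infty\}$. The projection to $(S^3,g_\rho)$ is $1$-Lipschitz, and it maps every homotopic loop to one homotopic to the sweepout by parallel spheres. That sweepout has width $4\pi\rho^2$ \cite{Alm65}. Hence our loop is nontrivial and has width $4\pi\rho^2$.
\end{proof}

\end{document}
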